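\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{df}{Definition}[section]
\newtheorem{lemma}[df]{Lemma}
\newtheorem{prop}[df]{Proposition}
\newtheorem{construction}[df]{Construction}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\Kos}{\mathsf K}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tfib}{tfib}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Orthogonal group actions on Khovanov homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We associate to every link and every Euclidean space $W$ a finite genuine $O(W)$-spectrum, whose equivariant stable homotopy type is a link invariant. The family is closed under geometric fixed points. It refines Khovanov homology when $W$ has large odd dimension, Szab\'o's homology when $W$ is a plane, and Lee homology when $W$ is a line. In particular, Szab\'o's homology has a stable homotopy refinement, and it is the homology of the fixed points of an involution on a Khovanov homotopy type.
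\end{abstract}

\maketitle

Khovanov homology \cite{Kho} was refined to a stable homotopy type by Lipshitz and Sarkar \cite{LS14}; see also \cite{HKK,LLS}. The Khovanov complex has two well-known combinatorial deformations. That of Lee \cite{Lee} has homology of rank $2^{|L|}$, where $|L|$ is the number of components of the link $L$. That of Szab\'o \cite{Sza} is defined over $\F_2$ by an explicit list of planar configurations. We denote its homology by $\Sz(L)$.

When the link is periodic, its Khovanov spectrum carries a cyclic group action \cite{BPS,SZ}, and Paliga \cite{Pal} proved that the two constructions of this action agree. A further symmetry is expected for \emph{every} link. The group $O(2)$ acts on the manifolds defining symplectic Khovanov homology. Sarkar, Seed and Szab\'o \cite{SSS}, building on \cite{SS}, proposed that localization for a reflection should produce Szab\'o's theory, and localization for the circle a theory of Lee's type. Among the questions closing \cite{LS18}, Lipshitz and Sarkar asked whether $O(2)$ acts on the Khovanov homotopy type. Involutions relating even and odd Khovanov spectra were found in \cite{SScS}, and a refinement of the Bar-Natan--Lee theory in \cite{San}. To our knowledge, no spatial refinement of Szab\'o's homology has been constructed.

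We construct one family of equivariant spectra which contains refinements of all three theories and relates them by passage to fixed points.

\begin{theorem}\label{main}
Let $L$ be an oriented link and $W$ a Euclidean space of dimension $d+1\geq1$. There is a finite genuine $O(W)$-spectrum $\X_W(L)$, whose equivariant stable homotopy type is an invariant of $L$, with the following properties.
\begin{enumerate}[(a)]
\item For every closed subgroup $H\subseteq O(W)$, the geometric fixed points are $\Phi^H\X_W(L)\simeq\X_{W^H}(L)$. They are contractible if $W^H=0$.
\item If $d$ is even and greater than the homological width of $\Kh(L;\Z)$, then
\[H_m(\X_W(L);\Z)\cong\bigoplus_{d(j+|L|)/2-i=m}\Kh^{i,j}(L;\Z).\]
\item If $d=1$, then $H_*(\X_W(L);\F_2)\cong\Sz(L)$. The spectral sequence of the cube filtration is Szab\'o's spectral sequence.
\item If $d=0$, then $\X_W(L)$ is a wedge of $2^{|L|}$ spheres, indexed by Lee's generators.
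\end{enumerate}
\end{theorem}

For example, let $O(2)$ act on $W=\R\oplus\R^2\oplus\det^{\oplus N}$, with $N$ large and even. We obtain an $O(2)$-spectrum with homology $\Kh(L;\Z)$. The fixed points of a reflection refine Szab\'o's homology, and those of the whole group refine Lee homology. Part (c) also gives $\Sz(L)$ an action of the Steenrod algebra. We work with homology; the Spanier--Whitehead duals have the cohomological convention of \cite{LS14}.

In two respects this is less than a complete answer to the question of \cite{LS18}. First, the spectra in (b) come from a new construction, and we do not prove that they are wedges of suspensions of the Lipshitz--Sarkar spectra. Second, the exact pattern of fixed points proposed in \cite{SSS} occurs for $W=\R^3$. There we obtain a spectral sequence from $\Kh(L;\Z)$ to $H_*(\X_W(L))$, but we prove that it degenerates only when the width is two.

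The construction gives each circle of a resolution a point of the unit sphere of $W$. Splits become diagonals, and merges become Pontryagin--Thom collapses. Cubes of diagonals appear in \cite{EH}, and cubes of manifolds with compact group actions in \cite{Kit}. The difficulty here is that cobordisms of positive genus produce excess intersections, which must be framed coherently.

Section \ref{sec:pre} fixes conventions. In Section \ref{sec:forms} we obtain the framings from a quadratic form on the edges of the diagram. Section \ref{sec:collapse} constructs the spectra and proves (a). Section \ref{sec:kh} proves (b) and (d), and Section \ref{sec:inv} proves invariance. In Section \ref{sec:sz} we prove (c), by lifting both complexes to a polynomial ring over which they are rigid. Section \ref{sec:per} returns to periodic links and proves the following.

\begin{theorem}\label{periodic}
Let $p$ be a prime and $\tilde L$ a $p$-periodic link with quotient $L$. Then, for every $W$,
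\[\dim H_*(\X_W(\tilde L);\F_p)\geq\dim H_*(\X_W(L);\F_p).\]
In particular, $\dim\Sz(\tilde L)\geq\dim\Sz(L)$ when $p=2$.
\end{theorem}

\section{Prerequisites}\label{sec:pre}

\subsection{The cube of resolutions}
Let $D\subset S^2$ be a diagram of a nonempty link, with $n=n_++n_-$ crossings and edge set $E$. A component without crossings counts as one edge. For $v\in\{0,1\}^n$, let $I_v$ be the set of circles of the resolution $v$. We regard circles as subsets of $E$. A Khovanov generator labels them by $1$ and $x$, and has gradings
\[i=|v|-n_-,\qquad j=\#1-\#x+|v|+n_+-2n_-.\]
The \emph{width} is the least number of consecutive diagonals $j-2i=\mathrm{const}$ which support $\Kh(L;\Z)$.

For a face $v\leq w$, a crossing is \emph{active} if $v$ and $w$ differ there. Resolving the other crossings gives a four-valent graph, whose components we call the \emph{components} of the face. Suppose a component contains $k$ active crossings, $a$ circles of $I_v$ and $b$ circles of $I_w$. The corresponding cobordism has genus $g$, where
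\[k=a+b-2+2g.\]
Along any path from $v$ to $w$, exactly $a-1+g$ of its saddles are merges. We write $m_v=(|v|+|I_0|-|I_v|)/2$ for the number of merges from $0$ to $v$. A two-dimensional face with a component of genus one is a \emph{ladybug}.

\subsection{Equivariant spectra and coherent cubes}
Put $G=O(W)$, let $S$ be the unit sphere of $W$, and let $\tau=W-1\in RO(G)$. We use orthogonal $G$-spectra \cite{MM}. The functors $\Phi^H$ are exact and monoidal, satisfy $\Phi^H\Sigma^\infty X\simeq\Sigma^\infty X^H$, and jointly detect equivalences. There is a cofibre sequence
\begin{equation}\label{sphere}
S^\tau\xrightarrow{\ \iota\ }S_+\xrightarrow{\ \varepsilon\ }S^0,
\end{equation}
in which $\iota$ represents the fundamental class.

Suppose $\cP$ is a simplicial category with objects $\{0,1\}^n$. Assume that $\cP(v,w)$ is a point for $v=w$, a contractible Kan complex for $v<w$, and empty otherwise. Then $\cP$ is equivalent to the cube. So a simplicial functor from $\cP$ to $G$-spectra determines a cube in the $\infty$-category of $G$-spectra. Concretely, one chooses a functor to $\cP$ from the free topological category on the cube, cell by cell, and obtains a homotopy coherent diagram in the sense of \cite{Vog}. We write $\tfib$ for the total fibre of a cube.

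\begin{lemma}\label{cancel}
Let $(X_{00},X_{10},X_{01},X_{11})$ be a square in a stable $\infty$-category, and $A\to X_{10}\to B$ a cofibre sequence. If $A\to X_{11}$ and $X_{00}\to B$ are equivalences, then the total fibre is $\Sigma^{-1}X_{01}$.
\end{lemma}
\begin{proof}
The square $(0,A,0,X_{11})$ has trivial total fibre. The quotient by it is $(X_{00},B,X_{01},0)$. This receives a map from $(0,0,X_{01},0)$, whose cofibre $(X_{00},B,0,0)$ again has trivial total fibre.
\end{proof}

\section{Quadratic forms on the cube}\label{sec:forms}

For $z\in\R^E$ and a crossing, let $z_1,\dots,z_4$ be the values on the incident edges in cyclic order, with $z_1,z_3$ on the overstrand. Define
\[Q(z)=\sum_{\text{crossings}}(z_1^2+z_3^2-z_2^2-z_4^2).\]
For $v\leq w$, let $H_{vw}\subseteq\R^E$ consist of those $z$ which satisfy $z_1+z_3=z_2+z_4$ at active crossings and are constant along both arcs of the resolution at the other crossings. Put $R_v=H_{vv}$; this is the space of functions constant on the circles of $I_v$.

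The space $H_{vw}$ is the $Q$-orthogonal sum of its subspaces $H_K$ supported on the components $K$ of the face. Inactive crossings contribute zero to $Q$ on it. The intersection $R_v\cap R_w$ consists of the functions constant on components. The form $Q$ is a relative of the Gordon--Litherland form \cite{GL} of the cobordism.

\begin{lemma}\label{form}
\begin{enumerate}[(1)]
\item If $K$ has $k$ active crossings, then $\dim H_K=k+1$. The form $Q$ on $H_K$ has signature zero and radical $(R_v+R_w)\cap H_K$.
\item For $u\leq v\leq w$, the subspaces $H_{uv}$ and $H_{vw}$ of $H_{uw}$ are orthogonal and intersect in $R_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume $k\geq1$. Colour the $k+2$ regions of $S^2\setminus K$ in checkerboard fashion, and orient the edges as the boundary of the black regions. Then $H_K$ is the cycle space of $K$. So it has dimension $k+1$, and every $z\in H_K$ comes from a function on regions, with $z_e$ the sum of the values on the two sides of $e$.

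At an active crossing $c$, let $p_c$ and $q_c$ be the differences of the two black values and of the two white values. Choose their signs so that $2p_cq_c$ is the sum of $z_e^2$ over incoming edges minus the sum over outgoing edges. Then $\sum p_cq_c=0$. The vectors $p$ and $q$ range independently over subspaces $\mathsf P,\mathsf Q\subseteq\R^k$ whose dimensions add up to $k$. Hence these subspaces are orthogonal complements. We have
\[Q=2\sum_c\epsilon_cp_cq_c,\]
where $\epsilon_c=\pm1$ records which colour is joined by the $0$-resolution at $c$. The functions on black regions and the functions on white regions give two isotropic subspaces which span $H_K$. So the signature is zero.

A vector lies in the radical exactly when $\epsilon p\in\mathsf P$ and $\epsilon q\in\mathsf Q$. Constancy along the resolution which joins the black regions at $c$ means $p_c=0$, and constancy along the other resolution means $q_c=0$. Thus vectors of $R_v$ or $R_w$ satisfy $\epsilon p=\pm p$ and $\epsilon q=\mp q$, and lie in the radical. Conversely, for a vector in the radical, the four parts $(p\pm\epsilon p)/2$ and $(q\pm\epsilon q)/2$ lie in $\mathsf P$ and $\mathsf Q$. Each comes from a vector of $R_v$ or $R_w$.

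(2) The statement about the intersection is immediate. Work in a component of the face $u\leq w$, and take $z\in H_{uv}$, $z'\in H_{vw}$. At each active crossing, either $z$ is constant along the $0$-resolution or $z'$ is constant along the $1$-resolution. Hence $p_cq'_c=0$ wherever the $0$-resolution joins black regions, and $q_cp'_c=0$ elsewhere. It follows that $\sum\epsilon_cp_cq'_c=\pm\sum p_cq'_c=0$, and likewise $\sum\epsilon_cq_cp'_c=0$.
\end{proof}

\begin{df}
Let $\cB(v,w)$ be the space of subspaces $U=\bigoplus_KU_K$, with $U_K\subseteq H_K$, such that $U\cap R_w=0$ and $U\oplus R_w$ is a maximal subspace of $H_{vw}$ on which $Q\geq0$.
\end{df}

By Lemma \ref{form}, $R_v\subseteq U\oplus R_w$, and $\dim U_K=a-1+g$ is the number of merges in $K$.

\begin{lemma}\label{linear}
The space $\cB(v,w)$ is contractible. If $U\in\cB(u,v)$ and $U'\in\cB(v,w)$, then $U\oplus U'\in\cB(u,w)$.
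\end{lemma}
\begin{proof}
Choose an orthogonal decomposition $H_K=(R_w\cap H_K)\oplus P\oplus N$, with $Q\geq0$ on $P$ and $Q$ negative definite on $N$. The possible $U_K$ are the graphs of linear maps $(f,f')\colon P\to(R_w\cap H_K)\oplus N$ with $-Q(f'z)\leq Q(z)$. These form a nonempty convex set.

For the second claim, Lemma \ref{form}(2) shows that $U\cap H_{vw}=0$ and that $Q\geq0$ on $U\oplus U'\oplus R_w$. The dimension is maximal because numbers of merges add.
\end{proof}

\section{Spatial refinements}\label{sec:collapse}

We now define maps that play the role of the box maps of \cite{LLS} and the star maps of \cite{Pal}.

\subsection{Collapse maps}
Let $M=S^E\subset W\otimes\R^E$, and put
\[Z_v=M\cap(W\otimes R_v)\cong S^{I_v},\qquad Z_{vw}=Z_v\cap Z_w.\]
For $u\leq v\leq w$ we have $Z_{uw}=Z_{uv}\cap Z_{vw}$. For $y\in M$ and $\xi\in\R^E$, let $y\xi\in W\otimes\R^E$ be the coordinatewise product. Given $U\in\cB(v,w)$, we embed $Z_w\times(W\otimes U)$ in $W\otimes\R^E$ by addition.

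\begin{df}
A \emph{collapse map} of type $U$ is a based $G$-map
\[\varphi\colon(Z_v)_+\wedge S^U\to(Z_w)_+\wedge S^{W\otimes U}\]
such that
\begin{enumerate}[(C1)]
\item $\varphi^{-1}(Z_w\times0)=Z_{vw}\times0$;
\item $\varphi(y,\xi)=y+y\xi+o(\rho)$ as $\rho=\dist(y,Z_{vw})+|\xi|$ tends to $0$, with equality for $\rho=0$.
\end{enumerate}
Let $\cP(v,w)$ be the simplicial set of continuous families $(U_t,\varphi_t)$ over simplices, with (C2) holding uniformly.
\end{df}

Collapse maps $\varphi,\varphi'$ of types $U,U'$ compose by
\[(y,\xi,\xi')\mapsto(\varphi'(y',\xi'),\zeta),\qquad\text{where }\varphi(y,\xi)=(y',\zeta).\]
The composite satisfies (C1) because $Z_{uw}=Z_{uv}\cap Z_{vw}$. Since $y'-y=O(\rho)$, its value is
\[y'+y'\xi'+\zeta+o(\rho)=y+y(\xi+\xi')+o(\rho).\]
So it is a collapse map of type $U\oplus U'$, and $\cP$ is a simplicial category.

\begin{lemma}\label{contractible}
For $v\leq w$, the simplicial set $\cP(v,w)$ is a contractible Kan complex.
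\end{lemma}
\begin{proof}
We first give a local model. For $y\in Z_v$ close to $Z_{vw}$, let $\bar y$ be the nearest point of $Z_{vw}$. Since $R_v\subseteq R_w\oplus U$ and $U$ splits over the components, we can write
\[y+\bar y\xi=y'+\zeta,\qquad y'\in W\otimes R_w,\quad\zeta\in W\otimes U.\]
Up to $O(\rho^2)$, the coordinates of $y-\bar y$ on a component $K$ are perpendicular to the common value $\bar y_K$. The same therefore holds for $y'-\bar y$. So normalizing the coordinates of $y'$ changes it by $O(\rho^2)$, and gives an equivariant germ satisfying (C2).

To first order, $\zeta$ is the sum of $\bar y\xi$ and a perpendicular term, the projection of $y-\bar y$ to $W\otimes U$. This projection is injective on the normal space of $Z_{vw}$ in $Z_v$. Hence $|\zeta|\geq c\rho$ for some $c>0$. In particular, every germ satisfying (C2) satisfies (C1) near $Z_{vw}\times0$.

Now take a family over the boundary of a simplex $\Delta$. Extend $U_t$ over $\Delta$ by Lemma \ref{linear}, and trivialize the resulting bundle. On a small invariant tubular neighbourhood of $Z_{vw}\times0$, the given maps differ from the local models by an error which is $o(\rho)$. Cone this error off linearly over $\Delta$, add it to the models, and normalize. This extends the family on the neighbourhood. On the rest of the domain we must extend a map into the complement of $Z_w\times0$ in the target. That complement contracts equivariantly to the basepoint, so the extension exists.
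\end{proof}

\subsection{The spectrum}
\begin{construction}\label{construction}
Over $\cB(0,v)$ consider the bundle of orthogonal $G$-spectra whose fibre over $A$ is
\[\Omega^A\Sigma^\infty\big((Z_v)_+\wedge S^{W\otimes A}\big).\]
Let $Y_v$ be its total space with the basepoint section collapsed. By Lemma \ref{linear},
\[Y_v\simeq(Z_v)_+\wedge S^{m_v\tau}.\]
A collapse map $\varphi$ of type $U$ sends the fibre over $A$ to the fibre over $A\oplus U$: smash a loop with the identity of $S^U$, and then apply $\varphi$. This makes $Y$ a simplicial functor on $\cP$, and hence a cube $Y(D)$. Define
\[\X_W(D)=\Sigma^{n_--s\tau}\tfib Y(D),\qquad s=\tfrac12(|I_0|-n_++2n_--|L|).\]
The number $s$ is an integer because $j\equiv|L|\pmod2$.
\end{construction}

\begin{prop}\label{properties}
\begin{enumerate}[(1)]
\item The restriction of $Y(D)$ to a face with initial vertex $v$ is the cube of the corresponding partially resolved diagram, suspended by $m_v\tau$.
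\item Adding a circle without crossings smashes the cube with $S_+$.
\item A splitting edge is a diagonal map. Its composite with $\varepsilon$ on either new circle is an equivalence.
\item A merging edge is the Pontryagin--Thom collapse onto a diagonal. Its precomposite with $\iota$ on either old circle is an equivalence.
\item $\Phi^H\X_W(D)\simeq\X_{W^H}(D)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Resolving inactive crossings only concatenates edges, and changes neither the quadratic spaces nor the collapse maps. Fix $A_0\in\cB(0,v)$. For $w$ in the face, restrict the bundle defining $Y_w$ to the subspaces $A_0\oplus U$ with $U\in\cB(v,w)$. This gives an equivalent subfunctor, which is the stated suspension.

(2) Smashing collapse maps with the identity of $S_+$ gives a functor between the two categories $\cP$. The assembly maps $Y_v(D)\wedge S_+\to Y_v(D\sqcup\bigcirc)$ are natural equivalences over it.

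(3) Here $U=0$ and $Z_{vw}=Z_v$, so $\varphi$ is the inclusion.

(4) If $C$ and $C'$ merge, take $U$ to be spanned by the indicator function of $C$. The local model is
\[(y_C,y_{C'},\xi)\mapsto(y_{C'},\ y_C-y_{C'}+\xi\bar y).\]
This is a tubular neighbourhood chart of the diagonal. So in homology the edge is the intersection product, up to sign, and the composite with $\iota$ is an isomorphism. The same holds on all geometric fixed points, which have the same form with $W^H$ in place of $W$.

(5) The restriction of a collapse map to $H$-fixed points is a collapse map for $W^H$. Since $G$ acts trivially on $A$, the natural map $\Omega^A\Sigma^\infty(X^H)\to\Phi^H\Omega^A\Sigma^\infty X$ is an equivalence. So $\Phi^HY$ is the cube for $W^H$. The normalizing suspensions correspond. If $W^H=0$, all $Z_v^H$ are empty.
\end{proof}

This proves Theorem \ref{main}(a).

\subsection{Localization over $M$}\label{local}
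Forget the group action, and let $O\subseteq M$ be open. Define $Y_v(O)$ as in Construction \ref{construction}, after deleting $(Z_v\setminus O)\times0$ from $(Z_v)_+\wedge S^{W\otimes A}$. By (C1) and (C2), these form a subfunctor of $Y$. The complement of the whole zero section is contractible, so excision gives
\[Y_v(O)\simeq(Z_v\cap O)_+\wedge S^{dm_v}.\]
Thus $O\mapsto C^*(Y_v(O);\F_2)$ defines a cube of complexes of sheaves $\cF_v$ on $M$, contravariant in $v$. The complex $\cF_v$ is the constant sheaf on $Z_v$, placed in degree $dm_v$. The equivalences in Proposition \ref{properties}(1) and (2) respect this localization.

\section{Khovanov and Lee homology}\label{sec:kh}

\begin{prop}\label{ss}
Let $d\geq2$ be even. There is a spectral sequence from $\Kh(L;\Z)$ to $H_*(\X_W(D);\Z)$, in which $\Kh^{i,j}$ has total degree $d(j+|L|)/2-i$. Its higher differentials have bidegrees $(dt+1,2t)$ with $t\geq1$.
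\end{prop}
\begin{proof}
Filter the total fibre by $|v|$, and write $1=[S]$ and $x=[\mathrm{pt}]$ in $H_*(S)$. The group $GL(A)$ acts on $S^{W\otimes A-A}$ with degree one, since $d$ is even. So an orientation of $W$ identifies $H_*(Y_v)$ with Khovanov's group at $v$.

By Proposition \ref{properties}, splits induce Khovanov's comultiplication. Merges induce his multiplication, up to a sign which is the same for all merges. Rescaling $H_*(Y_v)$ by the $m_v$-th power of this sign removes it. A generator has total degree
\[d(\#1+m_v-s)-|v|+n_-=d(j+|L|)/2-i.\]
Differentials lower this degree by one, which gives the stated bidegrees.
\end{proof}

A higher differential moves by $(d-1)t+1\geq d$ diagonals. Two different bidegrees with the same total degree are at least $d-1$ diagonals apart. So the spectral sequence degenerates when $d$ is at least the width, and there are no extensions when $d$ exceeds it. This proves Theorem \ref{main}(b).

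\begin{proof}[Proof of Theorem \ref{main}(d)]
For $d=0$ the set $M=\{\pm1\}^E$ is finite, and the cube is the wedge of the cubes $Y(\{y\})$ over $y\in M$. The vertices $v$ with $y\in Z_v$ form a face, possibly empty. The cube $Y(\{y\})$ vanishes off this face, and on it consists of spheres and equivalences. Its total fibre is therefore trivial unless the face is a single vertex, in which case it is a sphere. This happens exactly when $y$ changes sign along both strands at every crossing. Such $y$ are Lee's $2^{|L|}$ generators.
\end{proof}

\section{Invariance}\label{sec:inv}

We adapt the cancellation arguments of \cite{BN,LS14}, with the sequence \eqref{sphere} in place of the two labels of a small circle. In this section, a \emph{shift} is a suspension by $p+q\tau$, with integers $p,q$ independent of $W$.

\begin{prop}
The equivariant stable homotopy type of $\X_W(D)$ depends only on the oriented link.
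\end{prop}
\begin{proof}
It suffices to show that Reidemeister moves change $\X_W(D)$ by shifts. Indeed, Theorem \ref{main}(b) and the invariance of $\Kh(L)\neq0$ then give $p+qd=0$ for all large even $d$, so $p=q=0$. Each step below takes place in the category of cubes indexed by the crossings not involved in it. Equivalences can therefore be checked at vertices, using Proposition \ref{properties}.

\emph{First move.} Up to shifts, the new crossing gives a map $X\to X\wedge S_+$ or $X\wedge S_+\to X$. In the first case its composite with $\varepsilon$ is an equivalence, so its cofibre is $X\wedge S^\tau$. In the second case its precomposite with $\iota$ is an equivalence, so its fibre is $X$.

\emph{Second move.} The two crossings give a square in which $X_{10}$ has a small circle and $X_{01}$ is the simplified diagram. Apply Lemma \ref{cancel} to the sequence \eqref{sphere} for the small circle.

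We need one further observation about this move. Suppose that a small circle crosses a strand twice, both times over it or both times under it. There are two bigons, and hence two ways of removing the circle from the strand. Let $T$ be the total fibre of the square for these two crossings. Each removal gives a cofibre sequence $A\to T\to B$, coming from \eqref{sphere}. \emph{These two sequences are equivalent.}

To see this, note that both middle vertices of the square contain a small circle. Let $A_{10}$ and $A_{01}$ be their $S^\tau$-parts, and let $A$ be the total fibre of $(0,A_{10},A_{01},X_{11})$. The proof of Lemma \ref{cancel} identifies $A\to T$ with the desuspension of $A_{01}\to X_{01}$. With the two middle vertices exchanged, it identifies the same map with the desuspension of $A_{10}\to X_{10}$.

\emph{Third move.} Put $\gamma=\sigma_1\sigma_2$. Given the second move, it suffices to compare three parallel strands with the braid diagram $\gamma\sigma_1\gamma^{-1}\sigma_2^{-1}$. Resolve the middle letter $\sigma_1$ and the last letter $\sigma_2^{-1}$. Writing $e_i$ for the cup-cap tangles, we obtain a square whose middle vertices are, up to shifts,
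\[X_{10}=\tfib Y(\gamma e_1\gamma^{-1}e_2),\qquad X_{01}=\tfib Y(\gamma\gamma^{-1}).\]
The tangle $e_1\gamma^{-1}e_2$ contains a small circle crossing a strand twice as above. Let $A\to X_{10}\to B$ be the resulting sequence.

The bigon next to $e_1$ is present for both resolutions of the last letter. Removing it turns the corresponding edge at $X_{10}$ into a saddle involving a circle without crossings. Removing the bigon next to $e_2$ does the same for the other edge at $X_{10}$. The incoming edge splits this circle off, and the outgoing edge merges it. By the observation and Proposition \ref{properties}(3) and (4), both $X_{00}\to B$ and $A\to X_{11}$ are equivalences. Lemma \ref{cancel} reduces the square to $X_{01}$, and two second moves finish the proof.
\end{proof}

\section{Szab\'o's homology}\label{sec:sz}

In this section $W=\R^2$, we identify $S$ with $\R/\Z$, and coefficients are in $\F_2$. We classify certain lifts of the Khovanov cube to a polynomial ring. We then produce one such lift from $\X_W(D)$ and another from Szab\'o's formulas.

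\subsection{Koszul cubes}
Let $\Lambda=\F_2[\ell_e,r_e:e\in E]$, graded by $\Z^E$, with $\ell_e$ and $r_e$ in multidegree $e$. For $B\subseteq E$ put
\[\ell_B=\prod_{e\in B}\ell_e,\qquad r_B=\prod_{e\in B}r_e,\qquad f_B=\ell_B+r_B.\]
Let $\Kos_v$ be the Koszul complex of the regular sequence $(f_C)_{C\in I_v}$. Its basis is the set of Khovanov generators at $v$, and $\partial(1)=f_Cx$ on the circle $C$. The degree of a generator is the number of labels $1$. Its multidegree is the union of the circles labelled $1$. All maps below preserve multidegree. In particular, they never change the label at an edge from $x$ to $1$.

\begin{df}
A \emph{Koszul cube} is a family of $\Lambda$-linear maps $F_{vw}\colon\Kos_v\to\Kos_w$, for $v\leq w$, such that:
\begin{enumerate}[(1)]
\item $F_{vv}=\partial$, and on a $k$-dimensional face $F_{vw}$ lowers degree by $m_w-m_v+1-k$;
\item $\sum_{v\leq u\leq w}F_{uw}F_{vu}=0$;
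\item no edge map is null-homotopic.
\end{enumerate}
An isomorphism is conjugation by a map $\mathrm{id}+\sum_{v<w}h_{vw}$ of total degree zero. The \emph{specialization} is the filtered complex obtained by setting all $\ell_e=r_e=1$.
\end{df}

Let $\Ext^i(v,w)$ denote the homotopy classes of maps $\Kos_v\to\Kos_w$ lowering degree by $i$. Put $\nu=|I_v|-\kappa$, where $\kappa$ is the number of components of the face.

\begin{lemma}\label{ext}
We have $\Ext^i(v,w)=0$ for $i<\nu$. For an edge or a ladybug, $\Ext^\nu(v,w)=\F_2$.
\end{lemma}
\begin{proof}
The ring $\Lambda/(f_C:C\in I_w)$ is Cohen--Macaulay. By depth sensitivity of the Koszul complex, it suffices to show that the common zero set of the $f_C$, for $C\in I_v\sqcup I_w$, has codimension at least $|I_v|+|I_w|-\kappa$.

Stratify it by the set of vanishing coordinates. Call a circle dead if one of its coordinates vanishes. A dead circle has both a vanishing $\ell_e$ and a vanishing $r_{e'}$. Each edge lies on two circles of $I_v\sqcup I_w$, so there are at most as many dead circles as vanishing coordinates. The other circles impose the equations $\prod_{e\in C}\ell_e/r_e=1$ on a torus. Their characters satisfy at most one relation for each component. This gives the bound.

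By the K\"unneth formula, the second claim can be checked on each component. If $a=1$, we are counting maps of multidegree zero between cyclic modules, and the natural quotient map is the only nonzero one. For a merge of $C_1,C_2$ into $C$, a chain map has the form
\[1\otimes1\mapsto c\cdot1,\quad1\otimes x\mapsto\alpha x,\quad x\otimes1\mapsto\beta x,\qquad cf_C=f_{C_2}\alpha+f_{C_1}\beta.\]
There is a solution $(c,\alpha,\beta)=(1,r_{C_1},\ell_{C_2})$. For $c=0$, the only nonzero solution is $(\alpha,\beta)=(f_{C_1},f_{C_2})$, which is the boundary of $x\otimes x\mapsto x$.
\end{proof}

Consider a Koszul square for a ladybug with a single circle $C$. The two crossings cut $C$ into four quadrants. Each of the two splits of $C$ into circles $C_1,C_2$ is given by
\begin{equation}\label{split}
x\mapsto x\otimes x,\qquad1\mapsto\ell_{C_1}\,x\otimes1+r_{C_2}\,1\otimes x,
\end{equation}
or by the same formula with $\ell$ and $r$ exchanged. Let $\alpha\in\F_2$ be the coefficient of $1\mapsto1$ in the diagonal map of the square. For $e\in C$ put
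\[\lambda(e)=\alpha+\#\{\text{splits whose formula contains }\ell_e\}\in\F_2.\]
Conjugating by the homotopy $1\mapsto1\otimes1$ on a split changes both summands. Conjugating by the homotopy $x\otimes x\mapsto x$ on a merge changes neither. There are no other homotopies, so $\lambda$ is an invariant of the square.

The function $\lambda$ is constant on quadrants and differs on adjacent ones. Hence $\{\lambda=1\}$ is one of the two pairs of opposite quadrants, called \emph{right} and \emph{left} in \cite{LS14}. We call this pair the \emph{matching} of the square. Adding the identity, which generates $\Ext^\nu$, to the diagonal map switches the matching.

Call a Koszul cube \emph{right} if each of its ladybug faces is isomorphic to a square with the right matching, tensored with the Koszul complex of the remaining circles. Define \emph{left} cubes in the same way. Reflection of $S^2$ exchanges the two notions.

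\begin{prop}\label{rigid}
Any two right Koszul cubes for $D$ are isomorphic, and so are any two left ones.
\end{prop}
\begin{proof}
Suppose the cubes agree on faces of dimension less than $k$. On a $k$-dimensional face of total genus $g$ we have $m_w-m_v=\nu+g$. So the difference of the two maps defines a class in $\Ext^{\nu+g+1-k}(v,w)$. If this class vanishes, conjugation by a null-homotopy removes the difference and changes no other face of dimension at most $k$.

Since $k\geq2g$, Lemma \ref{ext} shows that the class can be nonzero only for an edge or a ladybug. On an edge, both maps represent the unique nonzero class. The homotopies used on edges are unique up to boundaries, because $\Ext^{\nu-1}=0$. So on a ladybug the class depends only on the isomorphism types of the two squares. It vanishes because their matchings agree.
\end{proof}

\subsection{The Koszul cube of the spectrum}

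\begin{prop}\label{geometric}
The filtered chain complex of $\X_{\R^2}(D)$ is equivalent to the specialization of a Koszul cube which is either right or left.
\end{prop}
\begin{proof}
Let $\mathcal K$ be the category whose objects are the subsets $B\subseteq E$, and whose morphisms $B\to B'$, for $B\subseteq B'$, are the monomials of multidegree $B'\setminus B$. A graded $\Lambda$-module gives a functor on $\mathcal K$. Free modules with generators in multidegrees $\{0,1\}^E$ give projective functors, with the same maps between them.

The cubes $[0,1]^B$ form a diagram on $\mathcal K$, in which $\ell_e$ and $r_e$ are the two face inclusions. They map to $M=(\R/\Z)^E$, with the other coordinates equal to zero. For a complex of sheaves $\cF$ on $M$, let $\Psi\cF(B)$ be the dual of the derived sections of its pullback to $[0,1]^B$.

The constant sheaf on $\R/\Z$ is the kernel of the difference map from the direct image of the constant sheaf on $[0,1]$ to the skyscraper at $0$. Taking the exterior tensor power of this resolution shows that the homotopy colimit of $\Psi\cF$ is dual to $R\Gamma(M,\cF)$. On a complex of projectives, this homotopy colimit is the specialization. Likewise, setting one pair $\ell_e=r_e=1$ corresponds to pushing forward along the projection that forgets $e$.

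Apply $\Psi$ to the cube $\cF_v$ of Section \ref{local}. The preimage of $Z_v$ in $[0,1]^B$ is a product over the circles $C\in I_v$. If $C\not\subseteq B$, the factor is the set of corners of $[0,1]^{C\cap B}$. If $C\subseteq B$, it is the set of corners together with the diagonal joining $\ell_C$ to $r_C$. Hence $\Psi\cF_v$ is $\Lambda/(f_C:C\in I_v)$, placed in degree $m_v$. Replace these modules by their resolutions $\Kos_v$. Homological perturbation gives a Koszul cube with the required specialization. Its edge maps are not null-homotopic, by Proposition \ref{properties}(3) and (4).

By Proposition \ref{properties}(1) and (2), each ladybug face comes from the two-crossing ladybug diagram, by subdividing edges and adding circles without crossings. Forgetting all but one edge in each quadrant does not change $\lambda$. So the matching is that of the two-crossing diagram. This diagram is unique up to orientation-preserving homeomorphism of $S^2$. The matchings are therefore all right or all left.
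\end{proof}

\subsection{Szab\'o's complex as a Koszul cube}
We recall the definition from \cite[Sections 2--4]{Sza}. Orient the surgery arc at each crossing. The map on a face is zero unless exactly one component has active crossings, and it acts as the identity on the other circles.

Regard this component as a ribbon graph of genus $g$. Its vertices are the starting circles, its edges are the arcs, and its faces are the ending circles. A \emph{leaf} is a starting circle of valence one, and a \emph{coleaf} is an ending circle with one side. An arc at a leaf has sign $+$ if it points towards the leaf, and sign $-$ otherwise. An arc at a coleaf has a sign given by the direction of its dual arc; which of the two conventions is used here will not matter. The nonzero terms are as follows.
\begin{enumerate}[(S1)]
\item All labels $1$ go to all labels $1$ in two cases. In type $A$, there are two circles joined by $k\geq1$ arcs which all point the same way. In type $C$, there is one circle with arcs on both sides, and any two arcs from opposite sides form a ladybug with a prescribed orientation. Reversing one arc of a ladybug exchanges the prescribed and unprescribed orientations.
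\item All labels $x$ go to all labels $x$ for the dual configurations, of types $B$ and $D$.
\item In type $E$, one starting circle $P$ is labelled $1$ and the others are leaves labelled $x$. One ending circle $Y$ is labelled $x$ and the others are coleaves labelled $1$. Every arc is at one of these leaves or coleaves, and all arcs have the same sign.
\end{enumerate}
For $k=1$ these are Khovanov's maps. Szab\'o proves that the sum over all faces is a differential, and that its homology and spectral sequence are link invariants.

We lift these maps to $\Lambda$. Terms (S1) and (S2) keep the coefficient $1$. A term (S3) receives the coefficient $r_{P\cap Y}$ if its sign is $+$, and $\ell_{P\cap Y}$ if its sign is $-$. We regard $\partial$ as the case of (S3) with no arcs, where both signs occur. Szab\'o's duality rule reverses the cobordism and exchanges the labels. It holds for the lifted maps, possibly after exchanging $\ell$ and $r$ throughout.

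\begin{prop}\label{lift}
The lifted maps form a Koszul cube which is either right or left.
\end{prop}
\begin{proof}
We prove that $\Omega=\sum_uF_{uw}F_{vu}$ vanishes, by induction on the number $k$ of arcs. Maps on different components commute, so we may assume that the face has a single component. By induction, $\partial\Omega=\Omega\partial$.

\emph{Step 1: leaves.} Suppose an arc $\beta$ attaches a leaf $Q$ at an edge $e$. By symmetry, assume that $\beta$ points towards $Q$. Let $F'$ and $\Omega'$ belong to the configuration with $Q$ and $\beta$ deleted.

First let $Q$ be labelled $x$. Adding $\beta$ to a face keeps exactly the terms divisible by $r_e$. That is, it applies the derivation $r_e\,\partial/\partial r_e$. The arc $\beta$ can be added to either factor of a composite. By the Leibniz rule, $\Omega=r_e\,\partial\Omega'/\partial r_e=0$ on these generators.

Now let $Q$ be labelled $1$. There are three contributions: merging $Q$ before $F'$, merging it after $F'$, and applying $\partial$ to $Q$ before the whole configuration. For a term of $F'$ which preserves the label at $e$, the first two agree and the third is zero. A term containing $r_e$ acquires the factors $r_Q$, $\ell_Q$ and $f_Q$, respectively. A term containing $\ell_e$ acquires $\ell_Q$, $\ell_Q$ and $0$. In each case the sum vanishes.

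By duality, we may now assume that there are no leaves or coleaves. Consider a coefficient of $\Omega$ with $i$ starting labels $1$ and $o$ ending labels $x$. Its degree gives
\[i+o+g=3.\]
If $i=0$ or $o=0$, no edge changes label. The coefficient is then the same as in Szab\'o's complex, and vanishes by his theorem. Up to duality, the cases $(i,o,g)=(2,1,0)$ and $(1,1,1)$ remain. Let $Y$ be the ending circle labelled $x$.

\emph{Step 2: the case $(2,1,0)$.} Let $P,P'$ be the starting circles labelled $1$. All edges of the other starting circles lie on $Y$. An arc meeting one of those circles therefore has $Y$ on both sides, and is a bridge of the planar ribbon graph.

There is no loop at $P$. Otherwise, an innermost loop on the side away from $P'$ would enclose a leaf or bound a coleaf. Likewise there is no loop at $P'$. If there were a bridge, both of its sides would contain cycles, and these would have to be such loops. So the graph consists of $P$ and $P'$ joined by $k\geq2$ arcs.

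Let $\beta_1,\beta_2$ be the arcs bounding $Y$. Each contribution is a map of type $A$, followed by a map (S3) on a subset of $\{\beta_1,\beta_2\}$. Put $\chi_t=1$ if $\beta_t$ has sign $+$ in the second map, and $\chi_t=0$ otherwise. The two arcs point the same way exactly when $\chi_1+\chi_2=1$. For $k=2$, the coefficient of $r_Y$ is thus $(\chi_1+\chi_2)+\chi_1+\chi_2=0$.

For $k\geq3$, all terms vanish unless the remaining arcs point the same way. Let $\eta_t=1$ if $\beta_t$ agrees with them, and $\eta_t=0$ otherwise. The coefficient of $r_Y$ is
\[(\eta_1+\chi_1)(\eta_2+\chi_2).\]
Neither factor changes when $\beta_1$ or $\beta_2$ is reversed. When $\eta_1=\eta_2=1$, one of them is zero. The coefficient of $\ell_Y$ vanishes in the same way.

\emph{Step 3: the case $(1,1,1)$.} Write $\Omega(P)$ for the coefficient in which $P$ is labelled $1$. Suppose there are at least two starting circles. The identity $\partial\Omega=\Omega\partial$, together with the case $o=0$, gives
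\[f_{P'}\Omega(P)=f_P\Omega(P').\]
Now $f_P$ and $f_{P'}$ are coprime, and $\Omega(P)$ has multidegree $P\cap Y$. Hence $\Omega(P)=cf_P$ with $c\in\F_2$ independent of $P$, and $c=0$ unless $Y$ is the only ending circle.

In that remaining case $k=a+1$. If no starting circle had valence two, there would be exactly two, both trivalent. In the sphere such a configuration has genus zero. So we can choose $P$ of valence two, with arcs $\beta,\gamma$. In each contribution to $\Omega(P)$, one factor is a map (S3) on a subset of $\{\beta,\gamma\}$ and the other is a map (S2).

Suppose both arcs point towards $P$, or both away from it. The whole configuration is then not of type $D$. So at most one of $r_P,\ell_P$ occurs, and $c=0$. Otherwise let $\beta$ point away from $P$. The coefficient of $r_P$ is the sum of the (S2) coefficients of the configuration and of its contraction along $\beta$. These agree: dually, deleting one of two adjacent parallel arcs with the same direction does not affect membership in type $C$. Again $c=0$.

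By duality, only the ladybug is left. Its diagonal map is zero or the identity, and commutes with $\partial$. By \eqref{split} and the merge formula, each of the two composites of edge maps sends $1$ to $0$ or to $f_Cx$. An orientation-preserving symmetry exchanges the two arcs, up to reversing both, so the composites agree. This proves $\Omega=0$.

The edge maps specialize to Khovanov's maps, so they are not null-homotopic. Finally, reversing one arc of a ladybug changes both $\alpha$ and one split formula, so it preserves $\lambda$. The rules are invariant under orientation-preserving homeomorphisms. Hence the matchings are all right or all left.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
Let $D'$ be obtained from $D$ by reflecting $S^2$ and switching all crossings. It is a diagram of the same link, with the same cube of resolutions. Applying Proposition \ref{lift} to $D$ and $D'$ gives one right and one left Koszul cube for $D$. By Propositions \ref{rigid} and \ref{geometric}, the filtered chain complex of $\X_{\R^2}(D)$ is equivalent to Szab\'o's complex of $D$ or of $D'$. By his invariance theorem, both give $\Sz(L)$ and its spectral sequence.
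\end{proof}

\section{Periodic links}\label{sec:per}

Let $\tilde D$ be a diagram invariant under a rotation group $\Gamma=\Z/p$, with quotient diagram $D$. We use external actions on homotopy coherent diagrams, as in \cite{SZ,Pal}. The homotopy colimit of such a diagram is a $\Gamma$-space, and its fixed set is the homotopy colimit of the fixed-point diagram \cite[Lemma 5.6]{SZ}.

\begin{proof}[Proof of Theorem \ref{periodic}]
The group $\Gamma$ preserves $Q$. It therefore acts on the category $\cP$ of $\tilde D$, compatibly with the functor $Y$. For invariant $v\leq w$, the proofs of Lemmas \ref{linear} and \ref{contractible} can be carried out equivariantly, and show that $\cP(v,w)^\Gamma$ is contractible. A chain in the cube is either fixed or has a free orbit. So we can choose the homotopy coherent diagram for $\tilde D$ one orbit of chains at a time, and obtain an external action.

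The total cofibre, formed levelwise, is an orthogonal $\Gamma$-spectrum. It is finite: for invariant $v$ and $A$,
\[Y_v\simeq(Z_v)_+\wedge S^{W\otimes A-A},\]
and the other vertices occur in free orbits.

Invariant functions on the edges of $\tilde D$ are functions on the edges of $D$. This identifies $H_{vw}^\Gamma$, $R_v^\Gamma$ and $Z_v^\Gamma$ with the corresponding spaces for $D$, and multiplies $Q$ by $p$. If $U\in\cB(v,w)$ is invariant, then $U\oplus R_w$ has an invariant negative definite complement. Hence $U^\Gamma$ belongs to the space $\cB$ for $D$. An invariant collapse map of type $U$ restricts to a collapse map of type $U^\Gamma$.

Restriction of loops to fixed points gives natural equivalences
\[\Phi^\Gamma\Omega^A\Sigma^\infty X\simeq\Omega^{A^\Gamma}\Sigma^\infty X^\Gamma.\]
So the geometric fixed points of the total cofibre for $\tilde D$ are the total cofibre for $D$. Non-equivariantly, these total cofibres are suspensions of $\X_W(\tilde L)$ and $\X_W(L)$. The Smith inequality for finite $\Gamma$-spectra gives the first claim, and Theorem \ref{main}(c) gives the second.
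\end{proof}

For $W$ of large odd dimension, Theorem \ref{periodic} recovers the inequality $\dim\Kh(\tilde L;\F_p)\geq\dim\Kh(L;\F_p)$ of \cite{SZ,BPS}.

\end{document}
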